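\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\title[Divisors of integer parts of quadratic polynomials]
{On the number of divisors of integer parts of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

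\begin{abstract}
We solve the divisor problem for the sequence $\fl{\alpha n^2+\beta n+\gamma}$ when $\alpha>0$ and $\beta$ are not both rational and neither is a Liouville number: its first $x$ terms have $(2+o(1))x\log x$ divisors in total. When $\beta/\alpha$ is rational, we also obtain a second main term and a power saving. The formula fails for some Liouville numbers $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
We write $\tau(m)$ for the number of positive divisors of $m$, and $\gamma_0$ for Euler's constant. For real $t$, the symbols $\fl t$, $\{t\}$ and $\|t\|$ stand for the integer part, the fractional part and the distance to the nearest integer.

Erd\H os~\cite{Er} showed that $\sum_{n\le x}\tau(f(n))$ has order $x\log x$ for every irreducible $f\in\Z[X]$. For quadratic $f$ there is an asymptotic formula, see Scourfield~\cite{Sc}, and Hooley~\cite{Ho} found a second main term and a power saving for $f(X)=X^2+a$.

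Less is known for integer parts of real functions. The study of $\tau$ on Beatty sequences $\fl{\alpha n}$ goes back to Abercrombie~\cite{Ab}; see~\cite{BG} for a survey. For the sequences $\fl{n^c}$, the widest range in which we know of an asymptotic formula is $1<c<6/5$, due to Wang and Zhang~\cite{WZ}.

Here we consider real quadratic polynomials
$$
P(X)=\alpha X^2+\beta X+\gamma\qquad(\alpha>0)
$$
and the sums
$$
S_P(x)=\sum_{\substack{n\le x\\ P(n)\ge1}}\tau(\fl{P(n)}).
$$
If $\alpha$ and $\beta$ are rational, then $\fl{P(n)}$ agrees with an integer polynomial along each residue class to a suitable modulus, and we are in the classical situation. Otherwise $\fl{P(n)}$ is uniformly distributed to every fixed modulus, which suggests the following question.

\begin{question}\label{q:main}
Suppose that $\alpha$ and $\beta$ are not both rational. Is it true that $S_P(x)\sim 2x\log x$?
\end{question}

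As far as we know, this has been open even for $P(X)=\sqrt2X^2$. The hyperbola method requires counting the $n\le x$ with $d\mid\fl{P(n)}$ for $d$ as large as $x$. For an integer polynomial this condition is periodic modulo $d$, and the classical proofs rest on that fact. Here there is no periodicity. Weyl sums do not suffice either, since even a square-root error term exceeds the expected count $x/d$ once $d>x^{1/2}$.

We give an affirmative answer whenever neither $\alpha$ nor $\beta$ is a Liouville number, and we show that some such condition is needed.

\subsection{Numbers of finite type}
An irrational number $\theta$ is of \emph{finite type} if, for some $\sigma\ge1$,
\begin{equation}\label{eq:type}
\|k\theta\|\gg k^{-\sigma}\qquad(k=1,2,\ldots).
\end{equation}
These are exactly the irrationals that are not Liouville numbers. They include all algebraic irrationals and almost all real numbers. If $\theta$ satisfies~\eqref{eq:type}, then so do $1/\theta$ and all nonzero rational multiples of $\theta$, with the same $\sigma$.

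\subsection{Statement of results}
Our first result is an analogue of Hooley's theorem. It applies in particular to $\fl{\alpha n^2+\gamma}$.

\begin{theorem}\label{thm:power}
Suppose that $\alpha$ satisfies~\eqref{eq:type} and that $\beta/\alpha\in\Q$. Then
$$
S_P(x)=2x\log x+(\log\alpha+2\gamma_0-2)\,x+O(x^{1-\kappa}),
$$
where $\kappa>0$ depends only on $\sigma$ and $\beta/\alpha$.
\end{theorem}

Theorem~\ref{thm:power} is proved in \S\ref{sec:power}. We have not tried to compute $\kappa$. Our second result, proved in \S\ref{sec:general}, has a weaker error term but no restriction on $\beta/\alpha$.

\begin{theorem}\label{thm:general}
Suppose that $\alpha$ is of finite type, or that $\alpha$ is rational and $\beta$ is of finite type. Then
$$
S_P(x)=(2+o(1))\,x\log x\qquad(x\to\infty).
$$
\end{theorem}

Both proofs treat $\fl{P(n)}=dm$ as an inequality for an indefinite quadratic form in $d$, $m$ and $n$. We count its solutions with unipotent flows, by the method of Dani and Margulis~\cite{DM} and Eskin, Margulis and Mozes~\cite{EMM}; see~\cite{MM} for inhomogeneous forms. The main outside input is the effective equidistribution theorem of Lindenstrauss, Mohammadi, Wang and Yang~\cite{LMWY}.

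The closest earlier results are the asymptotic formulas of Kim~\cite{Kim} and of~\cite{LMWY} for ternary forms. They count solutions in a ball, so they see only factorizations with $d,m\ll x$, and these contribute $O(x)$ to $S_P(x)$. We must treat all sizes of $d$ at once. This calls for estimates that are uniform along a long unipotent orbit, which we derive from the special shape of the form.

\begin{remark}
For $P(X)=\alpha X^2$ and a residual set of $\alpha>0$, the ratio $S_P(x)/(x\log x)$ is unbounded. Indeed, let $a,b$ be positive integers and $a/b<\alpha<a/b+x^{-2}$. For $n=bk\le x$ we have $\fl{\alpha n^2}=abk^2$, so that
$$
S_P(x)\ge\sum_{k\le x/b}\tau(k^2)\gg_b x(\log x)^2.
$$
Hence for every $K$, the set of $\alpha$ with $S_P(x)>Kx\log x$ for some $x>K$ contains a dense open set. The claim follows from Baire's theorem.
\end{remark}

\section{Preliminaries}

From now on $x$ is large, and implied constants may depend on $P$. We put
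$$
\xi=\frac{\beta}{2\alpha},\qquad c=\alpha^{-1/2},\qquad \rho=\frac1{16\sigma^2},\qquad \eta=\frac{\rho}{2\sigma}.
$$

\subsection{Discrepancy bounds}
The following estimates are of a standard kind; we include a proof for the sake of the uniformity in $d$.

\begin{lemma}\label{lem:weyl}
Let $\theta$ satisfy~\eqref{eq:type}, and let $M\ge1$.

\noindent{\rm(a)} Let $d$ be a positive integer, and let $g$ be a real polynomial of degree one or two with leading coefficient $\theta/d$. For every interval $I\subseteq[0,1)$,
$$
\#\{n\le M:\{g(n)\}\in I\}=|I|M+O(d^{1/2}M^{1-\rho}).
$$

\noindent{\rm(b)} For $\eps>0$ and $1\le M'\ll M$,
$$
\#\{n\le M:\|\theta n^2\|\le\eps\}\ll M\eps^\eta,\qquad
\#\{i\le M',\,j\le M:\|\theta ij\|\le\eps\}\ll M'M\eps^\eta.
$$
\end{lemma}

\begin{proof}
We first show that for $h,M'\ge1$, with $h$ an integer,
\begin{equation}\label{eq:recip}
\sum_{v\le M'}\min\bigl(M,\|hv\theta/d\|^{-1}\bigr)\ll dh^\sigma M'M^{1-1/(4\sigma)}.
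\end{equation}
Split the range into blocks of $L=\lceil M^{1/(2\sigma)}\rceil$ consecutive integers. Within a block, the points $hv\theta/d$ are separated modulo one by some $s\gg d^{-1}(hL)^{-\sigma}$. In the first block they are also at distance at least $s$ from zero. So each block contributes $O(s^{-1}\log 2L)$, plus at most $2M$ for each of the at most $M'/L$ blocks after the first. This gives~\eqref{eq:recip}.

Apply~\eqref{eq:recip} with $M'=1$ in degree one, and after Weyl differencing with $M'=M$ in degree two. In both cases
$$
\sum_{n\le M}e^{2\pi ihg(n)}\ll d^{1/2}h^{\sigma/2}M^{1-1/(8\sigma)}.
$$
The Erd\H os--Tur\'an inequality with $h\le M^{1/(8\sigma^2)}$ now yields (a).

In (b) we may assume $\eps<1$. By (a), the first count is $O(M(\eps+M^{-\rho}))$. By~\eqref{eq:recip} and the same use of the Erd\H os--Tur\'an inequality, the second is $O(M'M(\eps+M^{-\rho}))$. If either count is nonzero, then $\eps\gg M^{-2\sigma}$ by~\eqref{eq:type}, and so $M^{-\rho}\ll\eps^\eta$.
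\end{proof}

\subsection{Lattices and grids}
Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and let $|\cdot|$ be the supremum norm. Put
$$
\langle y,z\rangle=y_2z_2-y_1z_3-y_3z_1,\qquad Q(y)=\langle y,y\rangle.
$$
Let $G=\SL_3(\R)$, and let $H$ be the identity component of $\mathrm{SO}(Q)$. This is the image of a principal $\SL_2(\R)$ in $G$, and it contains
$$
a_T=\begin{pmatrix}T&0&0\\0&1&0\\0&0&T^{-1}\end{pmatrix},\qquad
u_r=\begin{pmatrix}1&r&r^2/2\\0&1&r\\0&0&1\end{pmatrix}\qquad(T>0,\ r\in\R).
$$
Note that $a_Tu_r=u_{Tr}a_T$. We write $U=\{u_r:r\in\R\}$.

Let $X_0$ be the space of lattices of covolume $(2\alpha)^{-1}$ in $\R^3$. For $\Lambda\in X_0$, let $\Lambda^\sharp$ be its dual with respect to $\langle\cdot,\cdot\rangle$, so that $(h\Lambda)^\sharp=h\Lambda^\sharp$ for $h\in H$. The \emph{height} $\hgt(\Lambda)$ is the maximum of $1$ and of $|y|^{-1}$ over all nonzero $y\in\Lambda\cup\Lambda^\sharp$.

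A \emph{grid} is a translate $\cM=\Lambda+w$ of some $\Lambda\in X_0$. We put $\Lambda(\cM)=\Lambda$ and $\hgt(\cM)=\hgt(\Lambda)$. Our basic lattice, its dual and our basic grid are
$$
\Lambda_0=(2\alpha)^{-1}\Z\times\Z\times\Z,\qquad \Lambda_0^\sharp=\Z\times\Z\times2\alpha\Z,\qquad \cL=\Lambda_0-\xi e_2.
$$
The lattices $u_r\Lambda_0$, $r\in\R$, have bounded height, because the orbit of $\Lambda_0$ under the upper unitriangular group is compact.

If $\xi\in\Q$, then $X_\xi=G\cL$ is a finite cover of $X_0$. It is isomorphic to $G/\Gamma$ for a congruence subgroup $\Gamma\subseteq\SL_3(\Z)$ depending only on $\xi$. We give it the metric induced by a right-invariant Riemannian metric on $G$, and we denote its invariant probability measure by $\mu$.

We use three standard facts; see~\cite[\S3]{EMM} for the last two. The sets $\{\hgt\le Y\}$ are compact. A grid $\cM$ has $O(R^3\hgt(\cM))$ points in any ball of radius $R\ge1$. The function $\hgt$ is square integrable with respect to $\mu$.

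For $Y\ge1$ we fix a smooth function $\chi_Y$ on $X_0$, viewed also as a function of grids, such that
$$
\one_{\hgt\le Y}\le\chi_Y\le\one_{\hgt\le4Y}
$$
and each derivative of $\chi_Y$ along $G$ is bounded independently of $Y$. It is obtained by convolving $\one_{\hgt\le2Y}$ with a fixed bump function on $G$.

For a bounded Borel function $f$ with compact support in $\R^3\setminus\{0\}$, put
$$
\widehat f(\cM)=\sum_{y\in\cM}f(y).
$$
Thus $\widehat f\ll_f\hgt$. The next lemma is a form of Siegel's mean value theorem.

\begin{lemma}\label{lem:siegel}
If $\xi\in\Q$, then $\int_{X_\xi}\widehat f\,d\mu=2\alpha\int_{\R^3}f$.
\end{lemma}

\begin{proof}
The left side defines a $G$-invariant Radon measure on $\R^3\setminus\{0\}$, hence a multiple of Lebesgue measure. Evaluating it on large punctured balls, dominated convergence shows that the multiple is $2\alpha$.
\end{proof}

\subsection{Equidistribution theorems}
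An $H$-orbit is \emph{periodic} if it has finite volume with respect to a fixed Haar measure on $H$. We need the following case of~\cite[Theorem~1.1]{LMWY}.

\begin{lemma}\label{lem:LMWY}
Let $\xi\in\Q$. There are $A,\kappa_0>0$ and a Sobolev norm $\cS$, depending only on $\Gamma$, with the following property. Let $\cM$ lie in a compact subset of $X_\xi$, let $R$ be large in terms of that subset, and let $T\ge R^A$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] For all $\varphi\in C_c^\infty(X_\xi)$,
$$
\Bigl|\int_0^1\varphi(a_Tu_r\cM)\,dr-\int\varphi\,d\mu\Bigr|\le\cS(\varphi)R^{-\kappa_0}.
$$
\item[(ii)] There is $\cM'\in X_\xi$ such that $H\cM'$ is periodic of volume at most $R$ and
$$
\dist(\cM,\cM')\le R^A(\log T)^AT^{-2}.
$$
\end{enumerate}
\end{lemma}

In~\cite{LMWY} the lower bound for $R$ depends on the base point through its injectivity radius, so it is uniform on compact sets. About the norm we only need that it dominates the supremum norm, and that for some fixed $\ell$,
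\begin{equation}\label{eq:sob}
\cS(\varphi)\ll Y^\ell\|\varphi\|_{C^\ell}\qquad\text{if $\varphi$ is supported in }\{\hgt\le Y\}.
\end{equation}

In \S\ref{sec:general} we also use Ratner's classification of invariant measures~\cite{Ra}.

\begin{lemma}\label{lem:ratner}
Let $\Gamma_1$ be a lattice in a connected Lie group $G_1$, and let $U_1$ be an $\mathrm{Ad}$-unipotent one-parameter subgroup. Every ergodic $U_1$-invariant probability measure on $G_1/\Gamma_1$ is the $F$-invariant measure on a closed orbit of some closed connected subgroup $F\supseteq U_1$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:power}}\label{sec:power}

\subsection{Preliminary transformation and plan of the proof}\label{sec:plan}
Fix $n_0\ge|\xi|$ such that $P(n)\ge1$ for $n>n_0$. Let $V(x)$ be the number of pairs of positive integers $(d,n)$ with
\begin{equation}\label{eq:pairs}
n_0<n\le x,\qquad d\mid\fl{P(n)},\qquad d^2\le\fl{P(n)}.
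\end{equation}
Define $V'(x)$ in the same way, with the last inequality strict. Then
$$
S_P(x)=V(x)+V'(x)+O(1).
$$
Every estimate below holds for $V'$ as well as for $V$, so we speak only of $V$.

The divisibility condition can be read in two ways:
\begin{equation}\label{eq:equiv}
d\mid\fl{P(n)}\iff\{P(n)/d\}\in[0,1/d)\iff P(n)-dm\in[0,1)\text{ for some }m\in\Z.
\end{equation}
Put $\delta=\rho/3$ and $D=x^\delta$, and write $V=V_{\rm large}+V_{\rm small}$ according as $d>D$ or $d\le D$. We proceed as follows.
\begin{itemize}
\item[(1)] For large $d$, the last condition in~\eqref{eq:equiv} turns the count into an integral of a function $\widehat f$ along the curve $r\mapsto a_Tu_r\cL$, where $T\asymp d$.
\item[(2)] We show that this curve is equidistributed. As $\widehat f$ is unbounded, we must also bound the contribution of the points of large height. Both steps use the Diophantine property of $\alpha$.
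\item[(3)] For small $d$, the middle condition in~\eqref{eq:equiv} leads to a discrepancy problem for $P(n)/d$. This step is standard; compare~\cite[\S3.3]{BS}.
\end{itemize}

We now carry out step (1), which is valid for every $P$. Throughout,
\begin{equation}\label{eq:range}
D\le T\le2\sqrt\alpha\,x\qquad\text{and}\qquad Z=3x/T,
\end{equation}
so that $Z\gg1$. For intervals $E\subseteq[1,2]$ and $J\subseteq[c/2,2x/T]$, let
$$
N(T;E,J)=\#\Bigl\{(d,n)\in\Z^2:\ \frac dT\in E,\ \frac{n+\xi}d\in J,\ d\mid\fl{P(n)}\Bigr\}.
$$
The points of $\cL$ are the vectors $y=(m/(2\alpha),-(n+\xi),d)$ with $m,n,d\in\Z$. They satisfy
$$
\alpha Q(y)+\gamma-\alpha\xi^2=P(n)-dm.
$$
Hence $\fl{P(n)}=dm$ if and only if $Q(y)\in I$, where $I$ is a fixed interval of length $1/\alpha$. Define
$$
f(z)=\begin{cases}z_3&\text{if }z_3\in E,\ |z_2|\le\frac12\text{ and }Q(z)\in I,\\0&\text{otherwise.}\end{cases}
$$
This function is supported in a fixed compact subset of $\{z_3>0\}$. Using $(Q(z),z_2,z_3)$ as coordinates, we find that
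\begin{equation}\label{eq:intf}
2\alpha\int_{\R^3}f=|E|.
\end{equation}

For $z=a_Tu_ry$ we have $z_3=d/T$, $z_2=dr-(n+\xi)$ and $Q(z)=Q(y)$. So $T\int_\R f(a_Tu_ry)\,dr$ equals $1$ if $d/T\in E$ and $\fl{P(n)}=dm$, and equals $0$ otherwise. The integrand vanishes unless $r$ is within $1/T$ of $(n+\xi)/d$. Let $J^+$ and $J^-$ be obtained by extending and shrinking $J$ by $1/T$ at both ends. Then $J^+\subseteq[c/3,Z]$, and
\begin{equation}\label{eq:sandwich}
T\int_{J^-}\widehat f(a_Tu_r\cL)\,dr\le N(T;E,J)\le T\int_{J^+}\widehat f(a_Tu_r\cL)\,dr.
\end{equation}

\subsection{Equidistribution}
In this subsection, $\alpha$ satisfies~\eqref{eq:type} and $\xi$ is any rational number; we also use the results with $\xi=0$. We first show that the whole orbit $U\cL$ keeps away from periodic $H$-orbits.

\begin{lemma}\label{lem:avoid}
Let $s\in\R$, $L\in[1,2]$ and $\cM=a_L^{-1}u_s\cL$. If $H\cM'\subseteq X_\xi$ is periodic of volume at most $R$, where $R\ge1$, then
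$$
\dist(\cM,\cM')\gg R^{-8-2\sigma},
$$
uniformly in $s$ and $L$.
\end{lemma}

\begin{proof}
Put $\eps=\dist(\cM,\cM')$ and $M=\lceil CR^2\rceil$, where $C$ is a large constant. We may assume that $\eps M^4$ is small, since otherwise there is nothing to prove. Then $a_L\cM'=gu_s\cL$ with $g=1+O(\eps)$. For each integer $n\in(s,s+M+1]$, the orbit $H\cM'$ contains
$$
\cM_n=u_{n-s}a_L\cM'=g_nu_n\cL,\qquad\text{where}\quad g_n=u_{n-s}\,g\,u_{s-n}=1+O(\eps M^4).
$$
These points lie in a fixed compact set. The lattice $u_n\Lambda_0$ contains
$$
u_n\Bigl(\frac{\fl{\alpha n^2}}{2\alpha},-n,1\Bigr)=\Bigl(-\frac{\{\alpha n^2\}}{2\alpha},0,1\Bigr).
$$
Therefore $\Lambda(\cM_n)$ contains a vector $v_n$ with $|v_n|\ll1$ and
$$
w_n:=\alpha Q(v_n)=\{\alpha n^2\}+O(\eps M^4).
$$

Fix a small compact neighbourhood $B$ of the identity in $H$, independent of $C$, such that $h\mapsto h\cM_n$ is injective on $B$ for all $n$. Each set $B\cM_n$ has volume $\gg1$. The lattice of any grid in $B\cM_n$ has bounded height and contains a vector of bounded norm at which $\alpha Q$ takes the value $w_n$. Such a lattice has only $O(1)$ vectors of bounded norm. So a given grid can lie in $B\cM_n$ for only $O(1)$ distinct values of $w_n$. Comparing volumes, we see that the $w_n$ take $O(R)$ distinct values, with a constant independent of $C$.

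Hence the $M$ differences $w_{n+1}-w_n$ take $O(R^2)$ values. If $C$ is large, two of them coincide, say those for $n\ne n'$. Since
$$
w_{n+1}-w_n\equiv(2n+1)\alpha+O(\eps M^4)\pmod 1,
$$
we get $\|2(n-n')\alpha\|\ll\eps M^4$. Now~\eqref{eq:type} gives $\eps\gg M^{-4-\sigma}$.
\end{proof}

\begin{lemma}\label{lem:equi}
There is $\kappa_1\in(0,1)$, depending only on $\sigma$ and $\xi$, such that for all $T\ge1$, all bounded intervals $J$ and all $\varphi\in C_c^\infty(X_\xi)$,
$$
\int_J\varphi(a_Tu_r\cL)\,dr=|J|\int\varphi\,d\mu+O\bigl((|J|+1)\cS(\varphi)T^{-\kappa_1}\bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $T$ is large. First let $J=[s,s+L]$ with $1\le L\le2$. Then
$$
a_Tu_{s+Lr}\cL=a_{TL}u_r\cM,\qquad\text{where}\quad\cM=a_L^{-1}u_s\cL,
$$
and $\cM$ lies in a fixed compact set. Apply Lemma~\ref{lem:LMWY} with $TL$ in place of $T$ and $R=T^{1/(A+8+2\sigma)}$. Lemma~\ref{lem:avoid} rules out (ii), so (i) holds. A longer interval is a union of at most $|J|$ intervals of this kind, and a shorter one is a difference of two.
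\end{proof}

We choose $\kappa_1$ and $\ell$ to be valid for both $X_\xi$ and $X_0$, and we put
$$
W=D^{\kappa_1/(2\ell+2)}.
$$
Thus $W\le D$, and $T^{-\kappa_1}\le W^{-2\ell-2}$ in the range~\eqref{eq:range}.

\subsection{Points of large height}
The next lemma describes the short vectors along our curve. It holds for every $\alpha>0$.

\begin{lemma}\label{lem:short}
Let $\Lambda=\lambda_1\Z\times\Z\times\lambda_3\Z$ be $\Lambda_0$ or $\Lambda_0^\sharp$. Put $\theta=(2\lambda_1\lambda_3)^{-1}$, so that $\theta=\alpha$ or $\theta=1/(4\alpha)$. Let $\eps>0$ be smaller than a suitable constant. Suppose that a nonzero vector $y=(\lambda_1m,-n,\lambda_3d)\in\Lambda$ with $d\ge0$ satisfies $|a_Tu_ry|\le\eps$ for some $r\in[c/3,Z]$. Then
$$
1\le d\ll\eps T,\qquad1\le n\ll dZ,\qquad|\theta n^2-dm|\le3\theta\eps^2,
$$
and the set of such $r$ has measure $O((\eps/(Td))^{1/2})$.
\end{lemma}

\begin{proof}
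The vector $z=a_Tu_ry$ has coordinates
$$
z_1=T\bigl(\lambda_1m-nr+\tfrac12\lambda_3dr^2\bigr),\qquad z_2=\lambda_3dr-n,\qquad z_3=\lambda_3d/T.
$$
If $d=0$, then $|z_2|\le\eps$ forces $n=0$, and then $|z_1|\ge T\lambda_1>\eps$. So $d\ge1$. The bounds for $d$ and $n$ follow from $|z_3|\le\eps$ and $|z_2|\le\eps$. Next, $\theta n^2-dm=\theta Q(y)=\theta Q(z)$, and $|Q(z)|\le3\eps^2$. Finally, $z_1$ is a quadratic polynomial in $r$ with leading coefficient $\gg Td$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:cusp}
Suppose that $\alpha$ satisfies~\eqref{eq:type}, and put $h(r)=\hgt(a_Tu_r\Lambda_0)$. Uniformly for $T$ as in~\eqref{eq:range} and $Y\ge1$,
$$
\int_{c/3}^Zh(r)\,\one_{h(r)>Y}\,dr\ll Z\bigl(Y^{-1}+W^{-\eta}\bigr).
$$
\end{lemma}

\begin{proof}
Let $m(Y)$ be the measure of the set of $r\in[c/3,Z]$ with $Y<h(r)\le2Y$. We bound it in two ways.

For $Y\ge4$, apply Lemma~\ref{lem:equi} on $X_0$ to $\chi_{2Y}-\chi_{Y/4}$. Using~\eqref{eq:sob} and the square integrability of $\hgt$, we get
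\begin{equation}\label{eq:m1}
m(Y)\ll Z\bigl(Y^{-2}+Y^\ell T^{-\kappa_1}\bigr).
\end{equation}
For $Y<4$ this bound is trivial.

Now let $Y>W$ and $\eps=1/Y$. If $h(r)>Y$, then Lemma~\ref{lem:short} applies to some vector $y$ of $\Lambda_0$ or $\Lambda_0^\sharp$. We count these vectors with $B\le d<2B$. We have $n\ll BZ\ll x$ and $\|\theta n^2\|\ll\eps^2$. By Lemma~\ref{lem:weyl}(b), there are $O(BZ\eps^{2\eta})$ choices for $n$. The product $dm$ is the integer nearest to $\theta n^2$, and it is not zero. So each $n$ gives at most $x^{o(1)}$ pairs $(d,m)$. Summing over powers of two $B\ll\eps T$, we obtain
\begin{equation}\label{eq:m2}
m(Y)\le x^{o(1)}\sum_BBZ\eps^{2\eta}\Bigl(\frac\eps{TB}\Bigr)^{1/2}\le x^{o(1)}ZY^{-1-2\eta}.
\end{equation}

The integral in the lemma is at most $\sum_{j\ge0}2^{j+1}Y\,m(2^jY)$. We use~\eqref{eq:m1} when $2^jY\le W$ and~\eqref{eq:m2} otherwise. This gives the bound
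$$
O\bigl(Z(Y^{-1}+W^{\ell+1}T^{-\kappa_1}+x^{o(1)}W^{-2\eta})\bigr),
$$
and the lemma follows.
\end{proof}

\subsection{Large $d$}\label{sec:large}

\begin{lemma}\label{lem:count}
Under the hypotheses of Theorem~\ref{thm:power}, uniformly in $T$, $E$ and $J$,
$$
N(T;E,J)=T|E||J|+O(xW^{-\eta}).
$$
\end{lemma}

\begin{proof}
Smoothing in the coordinates $(Q(z),z_2,z_3)$, we choose functions $f^\pm$ supported in a fixed compact subset of $\{z_3>0\}$ such that
$$
0\le f^-\le f\le f^+,\qquad\int(f^+-f^-)\ll W^{-1},
$$
and their derivatives of order $j$ are $O_j(W^j)$ for $j\ge0$. Put $\varphi^\pm=\chi_W\widehat{f^\pm}$. Then
$$
\varphi^-\le\widehat f\le\varphi^++O(\hgt\cdot\one_{\hgt>W}).
$$
A derivative of $\widehat{f^\pm}$ of order $j$ is $O(W^j\hgt)$, so $\cS(\varphi^\pm)\ll W^{2\ell+1}$ by~\eqref{eq:sob}. By Lemma~\ref{lem:siegel}, \eqref{eq:intf} and the square integrability of $\hgt$,
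$$
\int\varphi^\pm\,d\mu=|E|+O(W^{-1}).
$$
Lemmas~\ref{lem:equi} and~\ref{lem:cusp} now give
$$
\int_{J^\pm}\widehat f(a_Tu_r\cL)\,dr=|E||J^\pm|+O(ZW^{-\eta}).
$$
Since $TZ=3x$ and $|J^\pm|=|J|+O(1/T)$, the result follows from~\eqref{eq:sandwich}.
\end{proof}

We now sum over $T$. This step is again valid for every $P$. Let
$$
D^{-1}\le\Delta\le\tfrac14\min(1,c),\qquad E=(1,1+\Delta],\qquad T_i=D(1+\Delta)^i.
$$
Suppose that $N(T;E,J)=T|E||J|+O(\mathcal E(T))$ uniformly in $J$. Every $d>D$ in~\eqref{eq:pairs} lies in an interval $(T_i,T_{i+1}]$ with $i\ge0$ and $T_i\le2\sqrt\alpha\,x$. There are $O(\Delta^{-1}\log x)$ such intervals.

Let $T=T_i$, $d\in(T_i,T_{i+1}]$ and $r=(n+\xi)/d$. Then $\fl{P(n)}/d^2=\alpha r^2+O(D^{-2})$. Hence the inequalities in~\eqref{eq:pairs}, strict or not, imply that $r\in[c-\Delta,(1+\Delta)x/T]$. Conversely, they hold whenever $r\in[c+\Delta,(1-2\Delta)x/T]$. Both intervals have length $(x/T-c)_++O(\Delta x/T)$, where $t_+=\max(t,0)$. So these $d$ contribute
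$$
\Delta T\Bigl(\frac xT-c\Bigr)_++O\bigl(\Delta^2x+\mathcal E(T)\bigr)
=\int_{T_i}^{T_{i+1}}\Bigl(\frac xt-c\Bigr)_+dt+O\bigl(\Delta^2x+\mathcal E(T)\bigr).
$$
Summing over $i$, we arrive at
\begin{equation}\label{eq:large}
V_{\rm large}=x\log\frac{\sqrt\alpha\,x}D-x+O\Bigl(D+\Delta x\log x+\sum_i\mathcal E(T_i)\Bigr).
\end{equation}

\subsection{Small $d$}
By~\eqref{eq:equiv} and Lemma~\ref{lem:weyl}(a), for $d\le D$ we have
\begin{equation}\label{eq:modd}
\#\{n\le x:d\mid\fl{P(n)}\}=\frac xd+O(d^{1/2}x^{1-\rho}).
\end{equation}
For such $d$, the conditions $n>n_0$ and $d^2<\fl{P(n)}$ exclude only $O(D)$ values of $n$. Since $D=x^{\rho/3}$, it follows that
\begin{equation}\label{eq:small}
V_{\rm small}=x\sum_{d\le D}\frac1d+O\bigl(D^{3/2}x^{1-\rho}+D^2\bigr)=x(\log D+\gamma_0)+O(x^{1-\delta}).
\end{equation}

\subsection{Final optimization}
By Lemma~\ref{lem:count}, we may take $\mathcal E(T)=xW^{-\eta}$ in~\eqref{eq:large}. Choosing $\Delta=W^{-\eta/2}$ and adding~\eqref{eq:small}, we get
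$$
V(x)=x\log x+\bigl(\tfrac12\log\alpha+\gamma_0-1\bigr)x+O\bigl(xW^{-\eta/2}\log x\bigr).
$$
The same formula holds for $V'(x)$, and $W$ is a positive power of $x$ whose exponent depends only on $\sigma$ and $\xi$. This proves Theorem~\ref{thm:power}.

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

\subsection{Plan of the proof}
In view of Theorem~\ref{thm:power}, we may assume that $\xi$ is irrational. We keep the notation of \S\ref{sec:power}. The relations~\eqref{eq:sandwich} and~\eqref{eq:large} remain available, so the main task is to replace Lemmas~\ref{lem:equi} and~\ref{lem:cusp}. There are two cases.

\medskip\noindent{\sc Case 1:} $\alpha$ satisfies~\eqref{eq:type}. We put $G_*=G$.

\medskip\noindent{\sc Case 2:} $\alpha$ is rational and $\beta$ satisfies~\eqref{eq:type}. We put $G_*=H$.

\medskip
Let $X_*=G_*\Lambda_0$, and let $\mu_*$ be its $G_*$-invariant probability measure. In Case~2 this measure exists because $Q$ is a rational form on $\Lambda_0$. In both cases,
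\begin{equation}\label{eq:base}
\int_s^{s+1}\varphi(a_Tu_r\Lambda_0)\,dr\longrightarrow\int\varphi\,d\mu_*\qquad(T\to\infty)
\end{equation}
for $\varphi\in C_c(X_*)$, uniformly in $s\in\R$. In Case~1 this follows from Lemma~\ref{lem:equi} with $\xi=0$. In Case~2 it is the equidistribution of expanding horocycle arcs, which is uniform for base points in a compact set; see~\cite[\S2]{KM}.

Let $\cY$ be the space of grids $\cM$ with $\Lambda(\cM)\in X_*$. It is a torus bundle over $X_*$ and a homogeneous space of $G_*\ltimes\R^3$. Let $\nu$ be its invariant probability measure.

\subsection{Equidistribution of grids}
The proof of the next lemma combines Ratner's theorem with a simple instance of the linearization method of~\cite{DM}.

\begin{lemma}\label{lem:grid}
For every $\varphi\in C_c(\cY)$, uniformly in $s\in\R$,
$$
\int_s^{s+1}\varphi(a_Tu_r\cL)\,dr\longrightarrow\int\varphi\,d\nu\qquad(T\to\infty).
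$$
\end{lemma}

\begin{proof}
Take sequences $T\to\infty$ and $s=s(T)$. The left side defines probability measures on $\cY$, which are tight by~\eqref{eq:base}. Let $\nu_\infty$ be a weak limit; we must show that $\nu_\infty=\nu$. This measure projects to $\mu_*$, and it is $U$-invariant since $u_ta_Tu_r=a_Tu_{r+t/T}$. As $U$ is ergodic on $(X_*,\mu_*)$, almost every ergodic component $\nu'$ of $\nu_\infty$ also projects to $\mu_*$.

By Lemma~\ref{lem:ratner}, $\nu'$ is the invariant measure on an orbit $F\cM$, where $U\subseteq F\subseteq G_*\ltimes\R^3$. The group $F$ projects onto $G_*$, since otherwise the image of $F\cM$ in $X_*$ would be null. So $\mathrm{Lie}(F)\cap\R^3$ is $G_*$-invariant, and it is either $\R^3$ or $\{0\}$. In the first case $\nu'=\nu$.

In the second case, the Levi--Malcev theorem shows that $F$ is the conjugate of $G_*$ by some translation $v$. Since $U\subseteq F$, we have $v\in\R e_1$. The stabilizer of the grid $\cM-v$ is then a lattice in $G_*$. By the Borel density theorem it fixes no nonzero vector, so its fixed points on $\R^3/\Lambda(\cM)$ form a finite group. Thus $\cM-v$ is a torsion point of this torus, of order $k$, say. Writing $[k](\Lambda+w)=\Lambda+kw$, we conclude that $kv\in[k]\cM'$ for every $\cM'\in F\cM$.

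It therefore suffices to prove that, for all positive integers $k$ and $C$, the set
$$
\mathcal N=\{\cM\in\cY:\ te_1\in[k]\cM\text{ for some }|t|<C\}
$$
is $\nu_\infty$-null. Fix $\eps\in(0,1)$, and for $b>0$ consider the boxes
$$
\Omega=\{z:|z_1|<C\eps^{-2},\ |z_2|,|z_3|<b\},\qquad
\Omega'=\{z:|z_1|<C,\ |z_2|,|z_3|<\eps b\}.
$$
Let $\mathcal B\subseteq X_*$ be the closed set of lattices having a nonzero vector in the closure of $2\Omega$. As $b\to0$, it decreases to a set of lattices having a nonzero vector on the line $\R e_1$, and that set is $\mu_*$-null. Fix $b<\min(\frac14,\|k\xi\|)$ with $\mu_*(\mathcal B)\le\eps$. Call $r\in[s,s+1]$ \emph{good} if $a_Tu_r\Lambda_0\notin\mathcal B$. By~\eqref{eq:base}, the $r$ that are not good have measure at most $\eps+o(1)$.

We have $[k](a_Tu_r\cL)=a_Tu_r\cL'$, where $\cL'=\Lambda_0-k\xi e_2$. For $y\in\cL'$, put $z(r)=a_Tu_ry$, and let $J$ be a component of $\{r\in[s,s+1]:z(r)\in\Omega\}$. Only finitely many pairs $(y,J)$ occur. For each of them $y_3\ne0$, as otherwise $|z_2|=|y_2|\ge\|k\xi\|>b$. So $z_2$ has slope at least $1$ in absolute value, and $J\ne[s,s+1]$. Since $z_3$ is constant, at some endpoint of $J$ we have $|z_1|=C\eps^{-2}$ or $|z_2|=b$. As $z_1$ is quadratic and $z_2$ is linear in $r$, Remez's inequality gives
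\begin{equation}\label{eq:remez}
|\{r\in J:z(r)\in\Omega'\}|\ll\eps|J|.
\end{equation}

Select a subfamily of these intervals with the same union, covering no point more than twice. Suppose that $r$ is good and $a_Tu_ry'\in\Omega'$ for some $y'\in\cL'$. Then $r$ lies in a selected interval $J$, attached to some $y$. Both $a_Tu_ry$ and $a_Tu_ry'$ lie in $\Omega$, so $y=y'$ because $r$ is good. Summing~\eqref{eq:remez}, we find that $a_Tu_r\cL'$ meets $\Omega'$ only for a set of $r\in[s,s+1]$ of measure $O(\eps)+o(1)$.

The set of $\cM$ for which $[k]\cM$ meets $\Omega'$ is open and contains $\mathcal N$. Hence $\nu_\infty(\mathcal N)\ll\eps$. Letting $\eps\to0$ completes the proof.
\end{proof}

\subsection{Points of large height}

\begin{lemma}\label{lem:cusp2}
Put $h(r)=\hgt(a_Tu_r\Lambda_0)$. For all large $Y$, uniformly in $E$ and in $T$ as in~\eqref{eq:range},
$$
\int_{c/3}^Z\widehat f(a_Tu_r\cL)\,\one_{h(r)>Y}\,dr\ll ZY^{-\eta}+o(Z)\qquad(x\to\infty).
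$$
\end{lemma}

\begin{proof}
Recall that $\widehat f\ll\hgt$. In Case~1 the bound follows from Lemma~\ref{lem:cusp}, which concerns only $\Lambda_0$.

In Case~2, put $\eps=1/Y$. By dyadic summation, it suffices to show that the $r\in[c/3,Z]$ with $h(r)>Y$ and $\widehat f(a_Tu_r\cL)\ne0$ have measure $O(Z\eps^{1+\eta})$.

Since $\alpha$ is rational, a fixed integer multiple of $\Lambda_0$ lies in $\Lambda_0^\sharp$. So for each such $r$ there is a primitive vector $w=(m,-n,2\alpha d)\in\Lambda_0^\sharp$ with $d\ge0$ and $|a_Tu_rw|\ll\eps$. Lemma~\ref{lem:short} applies to $w$, and for large $Y$ it forces $n^2=4\alpha dm$.

Moreover, $a_Tu_ry$ is bounded for some $y\in\cL$, so $\langle w,y\rangle\ll\eps$. As $\langle w,y\rangle\equiv n\xi\pmod1$, we get $\|n\xi\|\ll\eps$.

Write $4\alpha=a/b$ with positive integers $a$ and $b$. If a prime $p\nmid ab$ divided $d$ or $m$ to an odd power, it would divide all of $d$, $m$ and $n$, contrary to primitivity. Hence
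$$
d=k_1i^2,\qquad m=k_2j^2,\qquad n=kij,
$$
where $i,j\ge1$, the integers $k_1$ and $k_2$ divide $ab$, and $k=(4\alpha k_1k_2)^{1/2}$ is rational. If $B\le d<2B$, then $i\asymp B^{1/2}$ and $j\ll B^{1/2}Z$. Also $\|k'\xi ij\|\ll\eps$, where $k'$ is the numerator of $k$.

The number $k'\xi$ satisfies~\eqref{eq:type}, so by Lemma~\ref{lem:weyl}(b) there are $O(BZ\eps^\eta)$ such vectors $w$. Each accounts for a set of $r$ of measure $O((\eps/(TB))^{1/2})$. Summing over powers of two $B\ll\eps T$ gives the required bound.
\end{proof}

\subsection{Large $d$}
Fix $\Delta$, and let $E=(1,1+\Delta]$. Given a large $Y$, define $f^\pm$ and $\varphi^\pm=\chi_Y\widehat{f^\pm}$ as in the proof of Lemma~\ref{lem:count}, with $Y$ in place of $W$. Then $\varphi^\pm\in C_c(\cY)$, and
$$
\varphi^-\le\widehat f\le\varphi^++\widehat f\cdot\one_{\hgt>Y}.
$$
Integrating first over the torus fibres and using~\eqref{eq:intf}, we have
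$$
\int\varphi^\pm\,d\nu=2\alpha\int_{\R^3}f^\pm\cdot\int\chi_Y\,d\mu_*\longrightarrow|E|\qquad(Y\to\infty).
$$
Cover $J^+$ by at most $|J|+2$ unit intervals, and pack at least $|J|-2$ unit intervals into $J^-$. We apply Lemmas~\ref{lem:grid} and~\ref{lem:cusp2} in~\eqref{eq:sandwich}, letting first $x$ and then $Y$ tend to infinity. This shows that
$$
N(T;E,J)=T|E||J|+O(T)+o(x),
$$
uniformly in $T$ and $J$. Since $\sum_iT_i\ll x/\Delta$, the formula~\eqref{eq:large} yields
\begin{equation}\label{eq:large2}
V_{\rm large}=x\log(x/D)+O(\Delta x\log x)+o(x\log x).
\end{equation}

\subsection{Small $d$}
In Case~1, the proof of~\eqref{eq:small} needs no change. In Case~2, let $b$ be the denominator of $\alpha$. For $n=n_1+bdj$ we have
$$
P(n)/d\equiv P(n_1)/d+b\beta j\pmod1.
$$
We apply the linear case of Lemma~\ref{lem:weyl}(a), with $\theta=b\beta$, to each of the $bd$ residue classes $n_1$. The total error is $O(d(x/d)^{1-\rho})$. So~\eqref{eq:modd} holds, and therefore so does~\eqref{eq:small}.

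\subsection{Conclusion}
Adding~\eqref{eq:small} and~\eqref{eq:large2}, for $V$ and for $V'$, we obtain
$$
\limsup_{x\to\infty}\Bigl|\frac{S_P(x)}{x\log x}-2\Bigr|\ll\Delta.
$$
Since $\Delta$ can be taken arbitrarily small, Theorem~\ref{thm:general} follows.

\end{document}
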